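\documentclass[12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[parfill]{parskip}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{{\mathbb{S}^3}}
\newcommand{\eps}{\varepsilon}
\newcommand*\diff{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Singularities of infinite volume]{Constant $Q$-curvature metrics with a singularity of infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

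\begin{abstract}
We study isolated singularities of the Liouville equation $\Delta^2 u=e^{4u}$ in dimension four without assuming that the volume is finite. We prove that the volume at distance greater than $r$ from the singularity is always $o(r^{-2})$, and that its growth exponent is quantized. If the volume is asymptotic to $c\,r^{-\rho}$, then $\rho\in\{0,\frac12,1,\frac32\}$, and for $\rho>0$ it concentrates along $2\rho$ coplanar rays at equal angles. Conversely, all four exponents occur. In particular, we construct an entire solution on $\R^4$ with three ends, whose volume grows like $R^{3/2}$. The main tools are a monotonicity argument for logarithmic potentials in equilibrium and a classification of the homogeneous ones.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the solutions $u\in C^\infty(\overline{B_1}\setminus\{0\})$ of
\begin{equation}
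\label{eq}
\Delta^2 u=e^{4u}\qquad\text{on } B_1\setminus\{0\}\subset\R^4 ,
\end{equation}
with no condition at all at the origin. Equation \eqref{eq} says that the metric $e^{2u}|\!\diff x|^2$ has constant positive $Q$-curvature. We measure the strength of the singularity by the volume function
\[
V(r):=\int_{r<|x|<1}e^{4u}\diff x .
\]
The inversion
\begin{equation}
\label{inversion}
u(x)\mapsto u\left(\frac{x}{|x|^2}\right)-2\ln|x|
\end{equation}
preserves the equation and the volume. Statements about \eqref{eq} therefore also describe the behavior at infinity of solutions on $\R^4$ or on $\R^4\setminus\{0\}$. We write $\gamma:=8\pi^2$, so that $\Delta^2\ln\frac1{|x|}=\gamma\delta_0$.

\subsection{Overview of the problem}

Solutions of finite volume are well understood. The entire ones were classified by Lin \cite{Lin}, see also \cite{WeXu,Martinazzi} for higher dimensions and \cite{ChCh,WeYe} for existence. Conical singularities were treated by Hyder, Mancini and Martinazzi \cite{HyMaMa}, and recently in \cite{LLWY}. General point singularities were classified by K\"onig and Laurain. Their theorem, which is our starting point, reads as follows in dimension four.

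\begin{theoremA}[\cite{KoLa}]
Let $u\in L^1_{\rm loc}(\R^4)$ solve $\Delta^2u=e^{4u}$ on $\R^4\setminus\{0\}$, with $\int_{\R^4}e^{4u}<\infty$. Then
\[
u(x)=\frac1\gamma\int_{\R^4}\ln\left(\frac{1+|y|}{|x-y|}\right)e^{4u(y)}\diff y+p(x)+q\left(\frac x{|x|^2}\right)+\beta\ln|x| ,
\]
where $\beta\in\R$ and $p,q$ are polynomials of degree at most two which are bounded from above.
\end{theoremA}

Local results of this kind can be found in \cite{YaYa}. Much less is known when the volume is infinite. Radial solutions on $\R^3$, see \cite{BFFG}, give solutions on $\R^4$ which are independent of one variable. Albesiano \cite{Al} obtained periodic solutions from these by bifurcation. In such examples the volume of $B_R$ grows linearly.

In dimension two, infinite volume belongs to classical function theory. The solutions of $-\Delta u=e^{2u}$ on $\C$ are the functions $u=\ln\frac{2|f'|}{1+|f|^2}$ with $f$ meromorphic and locally injective. Their area can grow faster than any power of $R$. If it grows polynomially, the Schwarzian derivative of $f$ is a polynomial, and Nevanlinna's theory of such functions gives the following.

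\begin{theoremB}[\cite{Ne}, see also \cite{Er,EGLX}]
Let $-\Delta u=e^{2u}$ on $\R^2$, and suppose that $\int_{B_R}e^{2u}$ is unbounded and grows at most polynomially. Then its order of growth is $k/2$ for some integer $k\geq2$.
\end{theoremB}

The integer $k$ is the number of Stokes rays of a linear differential equation. The case $k=3$ is that of Airy's equation. In dimension four there is neither a developing map nor such a linear equation.

\subsection{Main results}

We show that a quantization like that of Theorem B nevertheless takes place in dimension four, and that it leaves only finitely many exponents.

Our first theorem extends the decomposition of Theorem A to all isolated singularities. It shows that, unlike in the plane, every singularity has finite order.

\begin{theorem}
\label{thm structure}
Let $u$ solve \eqref{eq}.
\begin{enumerate}
\item[(a)] We have $\int_{B_1}|x|^2e^{4u}\diff x<\infty$, and hence $V(r)=o(r^{-2})$. There are $\beta\in\R$ and a polynomial $q$ of degree at most two, with nonpositive quadratic part, such that as $x\to0$,
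\[
u(x)=\frac1\gamma\int_{B_1}\left(\ln\frac{|x|}{|x-y|}-\frac{x\cdot y}{|x|^2}\right)e^{4u(y)}\diff y+q\left(\frac{x}{|x|^2}\right)+\beta\ln|x|+O(|x|).
\]
\item[(b)] If $V(r)=o(r^{-1/2})$ as $r\to0$, then $\int_{B_1}e^{4u}<\infty$.
\end{enumerate}
\end{theorem}

We say that the singularity has \emph{growth exponent} $\rho$ if $V$ is regularly varying with index $-\rho$, that is,
\begin{equation}
\label{regular}
\lim_{r\to0}\frac{V(sr)}{V(r)}=s^{-\rho}\qquad\text{for every } s>0 .
\end{equation}
This holds, for instance, if $V(r)\sim c\,r^{-\rho}|\ln r|^a$. By Theorem \ref{thm structure}, necessarily $0\leq\rho\leq2$. The next theorem is our main classification result. It assumes no symmetry and no pointwise bound on $u$.

\begin{theorem}
\label{thm quantization}
Let $u$ solve \eqref{eq}. Suppose that the volume is infinite and that the singularity has a growth exponent $\rho<2$. Then
\[
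k:=2\rho\in\{1,2,3\}.
\]
Moreover, every sequence $r_j\to0$ has a subsequence along which
\[
\frac1{V(r_j)}\int_{B_1}\varphi\left(\frac x{r_j}\right)e^{4u}\diff x\to\frac1k\sum_{i=1}^k\int_0^\infty\varphi(s\omega_i)\,\frac{\rho\diff s}{s^{1+\rho}}\qquad\text{for all }\varphi\in C_c(\R^4\setminus\{0\}),
\]
where $\omega_1,\dots,\omega_k$ are equally spaced points on a great circle of $\Sph$.
\end{theorem}

Conversely, all three types exist. It is convenient to state this with the singularity at infinity.

\begin{theorem}
\label{thm existence}
For each $k\in\{1,2,3\}$ there are $c>0$ and a solution of $\Delta^2u=e^{4u}$ on $\R^4\setminus\{0\}$ such that
\[
\int_{B_R}e^{4u}\diff x\sim c\,R^{k/2}\qquad\text{as }R\to\infty .
\]
For $k=2,3$ the solution is smooth on all of $\R^4$. For $k=1$ it has a conical point: $u+\frac34\ln|x|$ is continuous at the origin.
\end{theorem}

The case $k=2$ is the known one mentioned above. The case $k=1$ shows that Theorem \ref{thm structure}(b) is sharp. The solution with $k=3$ is a four-dimensional counterpart of the metrics defined by Airy's equation. To our knowledge it is the first entire solution on $\R^4$ with superlinear volume growth. Together, these results determine all possible power laws.

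\begin{corollary}
\label{cor}
There is a solution of \eqref{eq} with $V(r)\sim c\,r^{-\rho}$ for some $c>0$ if and only if $\rho\in\{0,\frac12,1,\frac32\}$. There is an entire solution of $\Delta^2u=e^{4u}$ with $\int_{B_R}e^{4u}\sim c\,R^\rho$ for some $c>0$ if and only if $\rho\in\{0,1,\frac32\}$.
\end{corollary}

We do not know whether every singularity has a growth exponent. Nor do we exclude the borderline case $V(r)=r^{-2}L(r)$, with a slowly varying factor $L(r)\to0$. In these two situations our only result is Theorem \ref{thm structure}.

Let us describe the proofs and the origin of the ideas they use. Theorem \ref{thm structure} rests on spherical averages and Pohozaev identities, as in \cite{Lin,WeXu}. For Theorem \ref{thm quantization} we rescale $u$ and divide it by the volume. This is the method of limit sets from function theory \cite{Az}, which Eremenko \cite{Er} used to prove results like Theorem B. The limit is the logarithmic potential of a measure in equilibrium under its own attraction. In the plane such measures are the critical measures of \cite{MFRa}, and they are governed by a holomorphic quadratic differential.

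The difficulty is to show that in $\R^4$ the limit measure lies in a plane. We first prove that it is homogeneous, by a monotonicity argument in the spirit of Weiss \cite{Weiss}, compare \cite{DDWW} for a fourth order equation. For $\rho>\sqrt2$ the radial mode enters this argument with the wrong sign, and \eqref{regular} is what removes it. We then exclude non-planar cones by combining a convexity property of the potential on two-planes with the balance of forces between rays.

For Theorem \ref{thm existence} we solve the equation on large bounded domains with a weak harmonic external field. A rotational symmetry makes the Pohozaev identities agree with their planar versions up to errors of lower order. This gives two-sided volume bounds at all scales and lets us pass to the limit.

\section{Classification results}
\label{sec structure}

Here we prove Theorem \ref{thm structure}. In this section and the next we use \eqref{inversion} to move the singularity to infinity. Thus $u$ is a smooth solution of $\Delta^2u=e^{4u}$ on $\{|x|\geq1\}$, and we set
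\[
\diff\mu:=\gamma^{-1}e^{4u}1_{\{|x|>1\}}\diff x,\qquad N(R):=\mu(B_R)=\gamma^{-1}V(1/R).
\]
In the coordinates $x=e^t\omega$, with $\omega\in\Sph$, we have
\begin{equation}
\label{cylinder}
|x|^4\Delta^2=\partial_t^4+(2\Delta_\omega-4)\partial_t^2+\Delta_\omega^2 .
\end{equation}

\subsection{The behavior of $u-v$}

\begin{lemma}
\label{lem order}
We have $\int|y|^{-2}\diff\mu(y)<\infty$.
\end{lemma}

\begin{proof}
Let $m(t)$ and $F(t)$ be the averages of $u$ and of $|x|^4e^{4u}$ over $\{|x|=e^t\}$. By \eqref{cylinder} and Jensen's inequality,
\begin{equation}
\label{ode}
m''''-4m''=F\geq e^{4m}\qquad\text{for }t\geq0 .
\end{equation}
The function $Y:=e^{-2t}(m'''+2m'')$ satisfies $Y'=e^{-2t}F>0$. Suppose that $Y$ is positive somewhere. Since $(e^{2t}m'')'=e^{4t}Y$, it follows that $m''\to\infty$, and so $m\to\infty$. Fix $0\leq\chi\in C_c^\infty(0,1)$ with $\chi\not\equiv0$, and let $\chi_T:=\chi(\cdot-T)$. Testing \eqref{ode} with $\chi_T^8$ gives, for large $T$,
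\[
\int m^2\chi_T^8\leq C\int m\chi_T^4\leq C\left(\int m^2\chi_T^8\right)^{1/2}.
\]
This contradicts $m\to\infty$. Hence $Y\leq0$ and $\int_0^\infty e^{-2t}F\diff t\leq-Y(0)$, which is the claim.
\end{proof}

The kernel
\[
E(x,y):=\ln\frac{|y|}{|x-y|}-\frac{x\cdot y}{|y|^2}
\]
is $O(|x|^2/|y|^2)$ for $|y|\geq2|x|$. By Lemma \ref{lem order}, $v(x):=\int E(x,y)\diff\mu(y)$ is well defined, and $\Delta^2v=\gamma\mu$.

\begin{proposition}
\label{prop decomposition}
There are a symmetric matrix $A\geq0$, a vector $b$ and numbers $c,\beta$ such that
\begin{equation}
\label{decomposition}
u(x)=v(x)-Ax\cdot x+b\cdot x+c+\beta\ln|x|+h(x),
\end{equation}
where $|h|+|x||\nabla h|\leq C/|x|$ for $|x|\geq2$.
\end{proposition}

\begin{proof}
From $\ln(1+s)\leq s$ we get $E(x,y)\geq-\min\{\frac{|x|^2}{2|y|^2},\frac{2|x|}{|y|}\}$. By dominated convergence, $v(x)\geq-o(|x|^2)$. The function $H:=u-v$ is biharmonic for $|x|>1$, and $H\leq e^{4u}+o(|x|^2)$. So the average of $H^+$ over $B_{2R}\setminus B_R$ is $o(R^2)$.

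Expand $H$ in spherical harmonics. By \eqref{cylinder}, the coefficient of a harmonic of degree $l\geq1$ is a combination of $r^{l+2},r^l,r^{-l},r^{-l-2}$. The spherical mean is a combination of $r^2,1,\ln r,r^{-2}$. In particular the average of $|H|=2H^+-H$ over $B_{2R}\setminus B_R$ is $O(R^2)$, so no power larger than two occurs. The terms with powers $0,1,2$ form a polynomial of degree at most two. Those with negative powers sum to a function $h$ with the stated decay. Finally, the bound on $H^+$ shows that the quadratic part is nonpositive.
\end{proof}

\subsection{Singularities with slow volume growth}

For a Lipschitz vector field $\xi$ with compact support in $\{|x|>1\}$, integration by parts gives the Pohozaev identity
\begin{equation}
\label{pohozaev}
\int\xi\cdot\nabla u\diff\mu=-\frac14\int\dv\xi\diff\mu .
\end{equation}
After symmetrization, the potential of $\mu$ contributes to the left side through the bounded kernel
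\[
D_\xi(x,y):=\frac{(\xi(x)-\xi(y))\cdot(x-y)}{|x-y|^2}.
\]
For $\ell>0$ and $\xi_\ell(x):=x/(|x|+\ell)$ one computes, in any dimension,
\begin{equation}
\label{monotone field}
D_{\xi_\ell}(x,y)=\frac{\ell+J(x,y)}{(|x|+\ell)(|y|+\ell)},\qquad J(x,y):=\frac{(|x|+|y|)(|x||y|-x\cdot y)}{|x-y|^2}\geq0 .
\end{equation}

\begin{proposition}
\label{prop gap}
If $N(R)=o(R^{1/2})$, then $\mu$ is finite.
\end{proposition}

\begin{proof}
Let $G(\ell):=\int(|y|+\ell)^{-1}\diff\mu$. By assumption $G(\ell)=o(\ell^{-1/2})$. Also $v_0(x):=\int\ln\frac{|y|}{|x-y|}\diff\mu(y)$ converges, and $v_0\geq-C|x|^{1/2}$. After changing $b$, we may replace $v$ by $v_0$ in \eqref{decomposition}. Suppose that $b\cdot e>0$ for some $e\in\ker A$. Then $u$ grows at least linearly in the tube of radius one around the ray $\R_+e$, which contradicts the bound on $N$. Thus $b\perp\ker A$, and
\[
x\cdot\nabla(u-v_0)\leq C\qquad\text{for }|x|\geq2 .
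\]

Let $0\leq\chi\leq1$ be smooth, equal to one on $B_1$ and supported in $B_2$. For $\ell\geq1$ and $R\geq4$ put $\xi:=(\chi(x/R)-\chi(x/2))\,\xi_\ell$. Then \eqref{pohozaev} gives
\[
\frac12\iint D_\xi\diff\mu\diff\mu=\int\left(\frac14\dv\xi+\xi\cdot\nabla(u-v_0)\right)\diff\mu\leq CG(\ell).
\]
The field $\chi(x/2)\xi_\ell$ is supported in $B_4$ and has Lipschitz constant at most $C/\ell$. Its contribution to the double integral is therefore bounded in absolute value by $C/\ell\leq CG(\ell)$. For the field $\chi(x/R)\xi_\ell$, the pairs outside $B_R\times B_R$ contribute $O(N(2R)G(R))$, which tends to zero as $R\to\infty$. On $B_R\times B_R$ we use \eqref{monotone field}. In the limit we obtain $\ell G(\ell)^2\leq CG(\ell)$. Hence $\mu(\R^4)=\lim_{\ell\to\infty}\ell G(\ell)\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm structure}]
Apply \eqref{inversion} to Lemma \ref{lem order} and Propositions \ref{prop decomposition} and \ref{prop gap}, and note that $E(\frac x{|x|^2},\frac y{|y|^2})=\ln\frac{|x|}{|x-y|}-\frac{x\cdot y}{|x|^2}$.
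\end{proof}

\section{Proof of Theorem \ref{thm quantization}}
\label{sec quantization}

We assume that $N$ is unbounded and that $N(sR)/N(R)\to s^\rho$ for all $s>0$, with $\rho<2$. By Potter's bounds \cite[Theorem 1.5.6]{BGT}, for every $\eps>0$ we have $R^{\rho-\eps}\leq N(R)\leq R^{\rho+\eps}$ for large $R$. So $\rho>0$ by Proposition \ref{prop gap}. The same bounds show that the measures $\sigma_R:=\mu(R\,\cdot)/N(R)$ satisfy, for small $\eps$ and large $R$,
\begin{equation}
\label{potter}
\sigma_R(B_r)\leq C_\eps\max\{r^{\rho-\eps},r^{\rho+\eps}\}\qquad\text{for all }r>0.
\end{equation}
Let $R\to\infty$ along a sequence such that $\sigma_R\to\sigma$ vaguely. Then $\sigma(B_r)=r^\rho$ for all $r$. Enclosing a small ball in a thin annulus, we get
\begin{equation}
\label{frostman}
\sigma(B_\delta(x))\leq C\delta^{\min\{\rho,1\}}\qquad\text{for }0<\delta\leq1,
\end{equation}
where $C$ depends only on $\rho$ and on an upper bound for $|x|$. In particular $\sigma$ has no atoms. Our task is to identify $\sigma$.

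\subsection{The limit potential}

Set
\[
K(x,y):=\ln\frac{|y|}{|x-y|}-\frac{x\cdot y}{|y|^2}1_{\{|y|>1\}} .
\]
For a smooth vector field $\xi$ with compact support, the symmetrization of $\xi(x)\cdot\nabla_xK(x,y)$ is $\frac12K_\xi$, where
\[
K_\xi(x,y):=-D_\xi(x,y)-\frac{\xi(x)\cdot y}{|y|^2}1_{\{|y|>1\}}-\frac{\xi(y)\cdot x}{|x|^2}1_{\{|x|>1\}} .
\]
This kernel vanishes unless $x$ or $y$ lies in $\supp\xi$. It is bounded by $C(1+|x|+|y|)^{-2}$, and it is continuous $\sigma\otimes\sigma$-almost everywhere.

\begin{proposition}
\label{prop limit}
There is $b_*\in\R^4$ such that $U(x):=b_*\cdot x+\int K(x,y)\diff\sigma(y)$ is continuous, $U\leq0$ on $\R^4$, and
\begin{equation}
\label{equilibrium}
\frac12\iint K_\xi\diff\sigma\diff\sigma+\int\xi\cdot b_*\diff\sigma=0\qquad\text{for all }\xi\in C_c^\infty(\R^4\setminus\{0\};\R^4).
\end{equation}
\end{proposition}

\begin{proof}
Write $N=N(R)$ and $U_R(x):=(u(Rx)+\ln R)/N$. Then $\sigma_R$ has density $e^{4NU_R}/(\gamma N)$ on $\{|x|>1/R\}$. By \eqref{decomposition},
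\[
U_R(x)=W_R(x)+b_R\cdot x-L_R\,Ax\cdot x+e_R(x),\qquad W_R:=\int K(\cdot,y)\diff\sigma_R(y),
\]
where $e_R\to0$ in $C^1_{\rm loc}(\R^4\setminus\{0\})$ and
\[
L_R:=\frac{R^2}N\to\infty,\qquad b_R:=\frac RN\left(b-\int_{B_R}\frac y{|y|^2}\diff\mu\right).
\]
The last integral is $O(R^{(\rho-1)_++\eps})$, and $2(\rho-1)_+<\rho$. Hence $|b_R|^2=o(L_R)$. For $\xi$ as in \eqref{equilibrium}, identity \eqref{pohozaev} becomes
\begin{equation}
\label{approx equilibrium}
\frac12\iint K_\xi\diff\sigma_R\diff\sigma_R+\int\xi\cdot(b_R-2L_RAx)\diff\sigma_R=o(1).
\end{equation}
By \eqref{potter}, the double integral converges to $\iint K_\xi\diff\sigma\diff\sigma$.

Let $X:=\ker A$, and write $x=x^\top+x^\perp$ with $x^\top\in X$ and $x^\perp\in X^\perp$.

\textit{Step 1. The measure $\sigma$ is carried by $X$.} Take $\xi=\chi(x)x^\perp$ in \eqref{approx equilibrium}, with a cutoff $\chi\geq0$, and divide by $L_R$. In the limit, $\int\chi\,Ax\cdot x\diff\sigma=0$.

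\textit{Step 2. The upper bound.} Let $W:=\int K(\cdot,y)\diff\sigma(y)$, which is continuous by \eqref{frostman}. Define $W_R^\delta$ and $W^\delta$ by replacing $|x-y|$ with $\max\{|x-y|,\delta\}$ in $K$. Then $W_R\geq W_R^\delta$, and $W^\delta_R\to W^\delta$ locally uniformly by \eqref{potter}. Also $W^\delta\uparrow W$ as $\delta\downarrow0$.

Let $x_0\in X\setminus\{0\}$ and $\eta,\delta>0$. We claim that the inequality $W_R^\delta+b_R^\top\cdot x\geq2\eta$ cannot hold, along a subsequence, on a fixed small ball $O$ around $x_0$. Indeed, on the set $\{x\in O:|x^\perp|\leq1/R\}$ the terms $b_R^\perp\cdot x$ and $L_RAx\cdot x$ tend to zero uniformly. This set has measure at least $cR^{-4}$. So the inequality would give $\sigma_R(O)\geq cR^{-4}e^{4\eta N}/N\to\infty$, contrary to \eqref{potter}.

If $b_R^\top$ were unbounded, the claim would fail for a limit point $x_0$ of $b^\top_R/|b_R^\top|$. So we may assume that $b_R^\top\to b_*\in X$. The claim then gives $U\leq0$ on $X\setminus\{0\}$, and clearly $U(0)=0$. By Step 1 we have $U(x)\leq U(x^\top)$, so $U\leq0$ everywhere.

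\textit{Step 3. The equilibrium condition.} If $\xi$ takes values in $X$, then \eqref{equilibrium} is the limit of \eqref{approx equilibrium}. If $\xi$ takes values in $X^\perp$, both terms of \eqref{equilibrium} vanish by Step 1.
\end{proof}

Let $U_\delta$ and $\sigma_\delta$ be the convolutions of $U$ and $\sigma$ with a standard mollifier at scale $\delta$. Then
\begin{equation}
\label{mollified}
\lim_{\delta\to0}\int\xi\cdot\nabla U_\delta\diff\sigma_\delta=0\qquad\text{for all }\xi\in C_c^\infty(\R^4\setminus\{0\};\R^4).
\end{equation}
Indeed, after symmetrization this integral is an average of expressions like the left side of \eqref{equilibrium}, in which the arguments of $\xi$ and $D_\xi$ are shifted by at most $\delta$. So \eqref{mollified} follows by dominated convergence.

\subsection{A monotonicity argument}

\begin{proposition}
\label{prop homogeneous}
The function $U$ is homogeneous of degree $\rho$ and vanishes on $\supp\sigma$.
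\end{proposition}

\begin{proof}
Write $U(e^t\omega)=e^{\rho t}w(t,\omega)$.

\textit{Step 1. Uniform bounds.} The average of $K(x,y)$ over $\{|x|=r\}$ depends only on $r/|y|$. Since $\sigma(B_s)=s^\rho$, the average of $U$ over $\{|x|=r\}$ is a constant times $r^\rho$. That is,
\begin{equation}
\label{mean}
\int_\Sph w(t,\omega)\diff\omega\quad\text{is independent of } t.
\end{equation}
As $U\leq0$, the functions $s^{-\rho}U(s\,\cdot)$, $s>0$, are therefore bounded in $L^1(B_8)$. Their bi-Laplacians are $\gamma$ times measures which satisfy \eqref{frostman} uniformly in $s$. The logarithmic potential of the restriction of such a measure to $B_8$ is uniformly bounded on $B_8$. It is also uniformly bounded in $H^2(B_8)$, because
\[
\int_{B_8}|x-y|^{-2}|x-y'|^{-2}\diff x\leq C\ln\frac{32}{|y-y'|}\qquad\text{for }y,y'\in B_8 .
\]
The difference between $s^{-\rho}U(s\,\cdot)$ and this potential is biharmonic and bounded in $L^1(B_8)$. By interior estimates,
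\begin{equation}
\label{H2}
\|w\|_{L^\infty}+\sup_{T\in\R}\|w\|_{H^2((T,T+1)\times\Sph)}<\infty .
\end{equation}

\textit{Step 2. An integral identity.} Suppose for the moment that $U$ is smooth. By \eqref{cylinder}, the function $\mathcal Lw:=e^{-\rho t}|x|^4\Delta^2U$ equals
\[
w_{tttt}+(6\rho^2-4+2\Delta_\omega)w_{tt}+\mathcal Aw+4\rho\big(w_{ttt}+\Delta_\omega w_t+(\rho^2-2)w_t\big),
\]
where $\mathcal A:=\Delta_\omega^2+2\rho^2\Delta_\omega+\rho^4-4\rho^2$. Let $\chi\in C_c^\infty(\R)$. We multiply by $\psi:=\chi w_t+\frac12\chi'w$ and integrate over $\R\times\Sph$. Since $\mathcal A$ is self-adjoint on $\Sph$, we have $\int\psi\mathcal Aw=0$. Moreover,
\begin{align*}
\int\psi\,w_{tttt}&=\int\left(2\chi'w_{tt}+2\chi''w_t+\tfrac12\chi'''w\right)w_{tt},\\
\int\psi\,w_{tt}&=-\int\left(\chi'w_t+\tfrac12\chi''w\right)w_t,\\
\int\psi\,\Delta_\omega w_{tt}&=\int\left(\chi'\nabla_\omega w_t+\tfrac12\chi''\nabla_\omega w\right)\cdot\nabla_\omega w_t .
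\end{align*}
Integrating by parts once in the terms $w_{ttt}$ and $\Delta_\omega w_t$, we arrive at
\begin{equation}
\label{weiss}
\int\psi\,\mathcal Lw=-4\rho\int\chi\left(w_{tt}^2+|\nabla_\omega w_t|^2-(\rho^2-2)w_t^2\right)+\mathcal R .
\end{equation}
Each term of $\mathcal R$ is the integral of a product of three factors: a derivative of $\chi$, one of $w_t,w_{tt},\nabla_\omega w_t$, and a derivative of $w$ of order at most two. On the other hand, $\Delta^2U=\gamma\sigma$ gives
\[
\int\psi\,\mathcal Lw=\gamma\int|x|^{-2\rho}\left(\chi\,x\cdot\nabla U+\left(\tfrac12\chi'-\rho\chi\right)U\right)\diff\sigma ,
\]
where $\chi$ and $\chi'$ are evaluated at $\ln|x|$.

We apply these identities to $U_\delta$ and $\sigma_\delta$ and let $\delta\to0$. The right side of \eqref{weiss} converges by \eqref{H2}. The term containing $x\cdot\nabla U_\delta$ tends to zero by \eqref{mollified}. Since $U\leq0$, the result is
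\begin{equation}
\label{weiss limit}
\int\chi\diff M=\mathcal R+\frac\gamma2\int\chi'\,|x|^{-2\rho}|U|\diff\sigma ,
\end{equation}
where $M$ is the measure on $\R$ given by
\[
M(I):=4\rho\int_{I\times\Sph}\left(w_{tt}^2+|\nabla_\omega w_t|^2-(\rho^2-2)w_t^2\right)+\gamma\rho\int_{\{\ln|x|\in I\}}\frac{|U|}{|x|^{2\rho}}\diff\sigma .
\]

\textit{Step 3. Conclusion.} By \eqref{mean}, $w_t$ has mean zero on $\Sph$. Hence $\int_\Sph|\nabla_\omega w_t|^2\geq3\int_\Sph w_t^2$. Since $\rho^2-2<2$, the first integral in $M(I)$ is at least $c\|w_t\|^2_{H^1(I\times\Sph)}$. In particular $M\geq0$.

Choose $0\leq\chi\leq1$ equal to one on $[-T,T]$ and supported in $[-T-1,T+1]$, with derivatives bounded independently of $T$. Put $I_T:=\{T\leq|t|\leq T+1\}$. Then \eqref{H2} and \eqref{weiss limit} give
\[
M([-T,T])\leq C\big(M(I_T)^{1/2}+M(I_T)\big).
\]
By \eqref{H2} the right side is bounded, so $M(\R)<\infty$. Therefore $M(I_T)\to0$, and the same inequality shows that $M=0$. Thus $w_t=0$, and $U=0$ holds $\sigma$-almost everywhere. As $U$ is continuous, the proposition follows.
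\end{proof}

\subsection{Homogeneous equilibria}

Since $\gamma\sigma=\Delta^2U$, we now know that $\diff\sigma=\rho r^{\rho-1}\diff r\diff\tau(\omega)$ for a probability measure $\tau$ on $\Sph$.

Let $\Pi$ be a two-dimensional linear subspace. Differentiating the kernel gives, in the sense of distributions on $\Pi$,
\begin{equation}
\label{plane laplacian}
-\Delta_\Pi U=2\pi\,\sigma|_\Pi+\int_{\R^4\setminus\Pi}\frac{2\operatorname{dist}(y,\Pi)^2}{|x-y|^4}\diff\sigma(y).
\end{equation}
Write $-U=r^\rho f(\theta)$ in polar coordinates on $\Pi$. Then $f\geq0$, and $f''+\rho^2f$ is a nonnegative measure on the circle. In particular $f$ is Lipschitz.

\begin{proposition}
\label{prop planar}
The measure $\sigma$ is carried by a two-dimensional linear subspace.
\end{proposition}

\begin{proof}
Suppose that it is not.

\textit{Step 1. Reduction to finitely many rays.} Take two points of $\supp\tau$ at angle $\alpha\in(0,\pi]$, and a plane $\Pi$ containing them. In suitable polar coordinates, $f(0)=f(\alpha)=0$. The integral in \eqref{plane laplacian} is strictly positive. Testing $f''+\rho^2f$ with $\sin(\pi\theta/\alpha)$ therefore gives
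\[
\left(\rho^2-\frac{\pi^2}{\alpha^2}\right)\int_0^\alpha f(\theta)\sin\frac{\pi\theta}\alpha\diff\theta>0 .
\]
Hence $\alpha>\pi/\rho$. It follows that $\rho>1$ and $\tau=\sum_{i=1}^mc_i\delta_{\omega_i}$, with $c_i>0$ and $\sum c_i=1$. For $i\neq j$ let $\psi_{ij}$ be the angle between $\omega_i$ and $-\omega_j$. Then
\begin{equation}
\label{angles}
0\leq\psi_{ij}<\pi(\rho-1)/\rho<\pi/2 .
\end{equation}

\textit{Step 2. The equations for the rays.} The difference $U-\int E(\cdot,y)\diff\sigma(y)$ is linear and homogeneous of degree $\rho>1$, so it vanishes. For $1<\rho<2$ the potential of a ray is given by the classical formula \cite[Lecture 12]{Levin}
\[
\int_0^\infty E(x,s\omega)\,\rho s^{\rho-1}\diff s=-\frac\pi{\sin\pi\rho}\,|x|^\rho\cos\rho\psi ,
\]
where $\psi\in[0,\pi]$ is the angle between $x$ and $-\omega$. Thus $U(\omega_i)=0$ means that
\begin{equation}
\label{zero}
c_i\cos\rho\pi+\sum_{j\neq i}c_j\cos\rho\psi_{ij}=0 .
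\end{equation}
If $\rho\leq\frac32$, then \eqref{angles} gives $\cos\rho\psi_{ij}>-\cos\rho\pi\geq0$. This contradicts \eqref{zero} for an index $i$ with minimal $c_i$. So $\frac32<\rho<2$.

Next use \eqref{equilibrium} with $\xi=\chi e$, where $e\perp\omega_i$ and $\chi\geq0$ is a cutoff near $\omega_i$. The $i$-th ray does not contribute to the force on itself in direction $e$. So the gradient at $\omega_i$ of the potential of the other rays is parallel to $\omega_i$. Explicitly,
\begin{equation}
\label{force}
\sum_{j\neq i}c_ja_{ij}\,(\omega_j+\cos\psi_{ij}\,\omega_i)=0,\qquad a_{ij}:=\frac{\sin\rho\psi_{ij}}{\sin\psi_{ij}}>0 .
\end{equation}
Here and below, such quotients are extended by continuity to $\psi_{ij}=0$.

\textit{Step 3. A rank-one structure.} The Gram matrix of the $\omega_i$ is positive semidefinite, and its off-diagonal entries $-\cos\psi_{ij}$ are negative. By \eqref{force} it is singular. By the Perron--Frobenius theorem, its kernel is spanned by one vector $(p_i)$ with positive entries. Since the $\omega_i$ span at least three dimensions, $m\geq4$.

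Each relation \eqref{force} is then a positive multiple of $\sum p_j\omega_j=0$, say with factor $q_i$. Thus $a_{ij}=q_ip_j/c_j$ for $j\neq i$. As $a_{ij}$ is symmetric, $q_ic_i/p_i$ does not depend on $i$, and we normalize $(p_i)$ so that it equals one. Comparing all coefficients, we get
\begin{equation}
\label{rank one}
a_{ij}=q_iq_j\quad(i\neq j),\qquad\sum_{j\neq i}c_ja_{ij}\cos\psi_{ij}=c_iq_i^2 .
\end{equation}
By the concavity of the sine,
\[
a_{ij}\cos\psi_{ij}-\cos\rho\psi_{ij}=\frac{\sin(\rho-1)\psi_{ij}}{\sin\psi_{ij}}\geq\rho-1 .
\]
So \eqref{zero} and \eqref{rank one} give $(\rho-1)(1-c_i)\leq c_i(q_i^2+\cos\rho\pi)$, that is,
\begin{equation}
\label{c lower}
c_i\geq\frac{\rho-1}{q_i^2+d},\qquad d:=\rho-1+\cos\rho\pi\in(0,2).
\end{equation}

\textit{Step 4. The weights cannot sum to one.} We use $\sin s\geq s(1-s/\pi)$ on $[0,\pi]$. For $\psi$ in the range \eqref{angles} it gives $\sin2\psi\geq2\psi(2-\rho)/\rho\geq(2-\rho)\psi$. Hence
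\[
\sin\rho\psi\leq\sin2\psi+(2-\rho)\psi\leq2\sin2\psi ,
\]
which means that $a_{ij}\leq4\cos\psi_{ij}$. With $S:=\sum_jq_jp_j$ we obtain
\[
p_i=\sum_{j\neq i}p_j\cos\psi_{ij}\geq\frac{q_i}4\,(S-q_ip_i).
\]
Thus $q_ip_i\geq y_iS$, where $y_i:=q_i^2/(4+q_i^2)$. Summing over $i$ gives $\sum y_i\leq1$. Now
\[
\frac1{q_i^2+d}=g(y_i),\qquad g(y):=\frac{1-y}{d+(4-d)y},
\]
and $g$ is convex and decreasing on $[0,1]$. By \eqref{c lower} and Jensen's inequality,
\[
1\geq\sum_{i=1}^4c_i\geq4(\rho-1)\,g\left(\tfrac14\right)=\frac{12(\rho-1)}{3d+4}.
\]
In terms of $s:=\rho-\frac32\in(0,\frac12)$, this reads $\frac12+9s\leq3\sin\pi s$. But $3\sin\pi s\leq3\pi s<10s<\frac12+9s$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm quantization}]
Identify the plane $\Pi$ carrying $\sigma$ with $\C$. On $\Pi$ the function $U$ is continuous and $-\Delta_\Pi U=2\pi\sigma$. Hence $U\in H^1_{\rm loc}(\Pi)$. The proof of \eqref{mollified} applies equally to mollification within $\Pi$, with fields tangent to $\Pi$. Integrating by parts and letting $\delta\to0$, we find
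\[
\int_\Pi\left(2\,\nabla U\cdot(\nabla\xi)\nabla U-|\nabla U|^2\dv\xi\right)=0\qquad\text{for all }\xi\in C_c^\infty(\Pi\setminus\{0\};\Pi).
\]
This says that $(\partial_zU)^2$ is weakly holomorphic, and thus holomorphic, on $\C\setminus\{0\}$. It is homogeneous and not identically zero, so it is a monomial. Consequently $f'^2+\rho^2f^2$ equals a positive constant almost everywhere.

It follows that the zero set of $f$ has measure zero. This set contains $\supp\tau$, so it is not empty, and $f''+\rho^2f=0$ on its complement. Every component of $\{f>0\}$ is therefore an arc of length $\pi/\rho$ on which $f$ is a sine, and all these sines have the same amplitude. Hence there are exactly $k=2\rho$ arcs, and $\tau$ gives equal mass to their endpoints. Since $0<\rho<2$, we have $k\in\{1,2,3\}$. The inversion \eqref{inversion} turns this description of $\sigma$ into the statement of the theorem.
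\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}, given Theorem \ref{thm existence}]
The round metric gives $\rho=0$, and Theorem \ref{thm existence} gives the other exponents. Conversely, $V(r)\sim c\,r^{-\rho}$ implies $\rho<2$ by Theorem \ref{thm structure}. So either $\rho=0$ or Theorem \ref{thm quantization} applies.

It remains to exclude $\rho=\frac12$ for an entire solution. In that case let $\mu$ have density $\gamma^{-1}e^{4u}$ on all of $\R^4$. Then $u-v$ is entire, biharmonic and $O(|x|^2)$, so it is a polynomial. In the proof of Proposition \ref{prop limit} the error $e_R$ is now constant, and \eqref{equilibrium} holds for all $\xi\in C_c^\infty(\R^4;\R^4)$. If $\rho=\frac12$, then $\sigma$ is carried by a ray $\R_+\omega$, and homogeneity forces $U=\int\ln\frac{|y|}{|x-y|}\diff\sigma(y)$. So \eqref{equilibrium} reads $\iint D_\xi\diff\sigma\diff\sigma=0$. For $\xi=\chi(|x|)\omega$ with a nonincreasing cutoff $\chi\not\equiv0$, this integral is negative, a contradiction.
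\end{proof}

\section{Proof of Theorem \ref{thm existence}}

We first recall the case $k=2$. Let $u$ be the radial solution of $\Delta^2u=e^{4u}$ in $\R^3$ with $u(0)=0$ and $\Delta u(0)=-7$. As long as $\Delta u\leq-6$, we have $u\leq-r^2$ and hence $0\leq\Delta u+7\leq\int_0^\infty re^{-4r^2}\diff r=\frac18$. So $u$ is global and $e^{4u}\in L^1(\R^3)$. As a function on $\R^4$, it has the required volume growth.

From now on let
\[
(k,\beta)=(1,-\tfrac34)\qquad\text{or}\qquad(k,\beta)=(3,0).
\]

\subsection{A problem on bounded domains}

Write points of $\R^4=\C\times\R^2$ as $x=(z,x')$ and $y=(\zeta,y')$. Call a function \emph{symmetric} if it is invariant under $z\mapsto e^{2\pi i/k}z$ and under all rotations of $x'$. For $R\geq1$ let $\Omega_R:=\{|z|<R,\ |x'|<R\}$. We look for continuous symmetric solutions of
\begin{equation}
\label{problem}
u(x)=\lambda\re z^k+\int\ln\frac{|y|}{|x-y|}\diff\mu(y),\qquad\diff\mu=\frac\kappa\gamma\,|y|^{4\beta}e^{4u(y)}1_{\Omega_R}\diff y .
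\end{equation}
Note that $u(0)=0$. The parameters will always lie on the path
\begin{equation}
\label{path}
\{\lambda=0,\ 0\leq\kappa\leq1\}\ \cup\ \{0\leq\lambda\leq R^{-k/2},\ \kappa=1\}.
\end{equation}
All constants below are independent of $R,\lambda,\kappa$ and of the solution. In this section $N:=\mu(\R^4)$ denotes the total mass.

Call a Lipschitz field $\xi$ on $\overline{\Omega_R}$ \emph{admissible} if $\xi(0)=0$ and its outer normal component on $\partial\Omega_R$ is nonnegative. Integrating $\dv(|x|^{4\beta}e^{4u}\xi)$ over $\Omega_R$, we obtain for such fields
\begin{equation}
\label{poh bounded}
\iint D_\xi\diff\mu\diff\mu\leq\int\left(\frac12\dv\xi+2\beta\,\frac{\xi\cdot x}{|x|^2}+2\lambda\,\xi\cdot\nabla\re z^k\right)\diff\mu .
\end{equation}
Equality holds if $\xi$ vanishes on $\partial\Omega_R$. The origin causes no difficulty, because $\xi=O(|x|)$ and $\nabla u=O(|\ln|x||)$ there. The choice $\xi=x$ gives
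\begin{equation}
\label{total mass}
N\leq2(1+\beta)+2k\lambda R^k,\qquad\text{and hence}\qquad\lambda N\leq8 .
\end{equation}

\subsection{Reducing to the plane}

Let $s=|x'|$, $s'=|y'|$ and $d=|z-\zeta|$. The average of $x'\cdot(x'-y')/|x-y|^2$ over all rotations of $y'$ is
\[
\vartheta(x,y):=\frac12\left(1+\frac{s^2-s'^2-d^2}{\sqrt{(s^2-s'^2-d^2)^2+4s^2d^2}}\right).
\]
This is nonincreasing in $s'$. The expression under the root equals $(d^2+(s-s')^2)(d^2+(s+s')^2)$. It follows that
\begin{equation}
\label{theta}
0\leq\vartheta(x,y)\leq\frac{s^2}{s^2+d^2},\qquad\vartheta(x,y)+\vartheta(y,x)\geq1-\frac d{\sqrt{s^2+d^2}}\geq\frac{s^2}{2(s^2+d^2)} .
\end{equation}
Moreover, $\vartheta(x,y)+\vartheta(y,x)$ is the average of $|x'-y'|^2/|x-y|^2$ over the same rotations.

\begin{lemma}
\label{lem thin}
For every Borel function $\chi\geq0$ on $\C$ and every $r>0$,
\begin{equation}
\label{thin}
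\iint\chi(z)\vartheta(x,y)\diff\mu\diff\mu\leq\frac12\int\chi(z)\diff\mu,\qquad\int_{\{|z|<r\}}\frac{|x'|^2}{|x'|^2+4r^2}\diff\mu\leq2 .
\end{equation}
\end{lemma}

\begin{proof}
For Lipschitz $\chi$, the first inequality is \eqref{poh bounded} with $\xi=(0,\chi(z)x')$, since $\beta\leq0$. It is thus an inequality between two measures on $\C$, and extends to Borel functions. Taking $\chi=1_{\{|z|<r\}}$, we see that the integral of $\vartheta(x,y)+\vartheta(y,x)$ over $\{|z|,|\zeta|<r\}$ is at most $\mu(\{|z|<r\})$. The second inequality now follows from \eqref{theta}.
\end{proof}

For $\ell>0$ we put
\[
\phi_\ell(z):=\frac1{|z|^k+\ell},\qquad G(\ell):=\int\phi_\ell(z)\diff\mu .
\]

\begin{lemma}
\label{lem reduction}
Let $\Xi:\C\to\C$ be one of the functions $Z/(|Z|+\ell)$ and $|Z|/(|Z|+\ell)$. Let $\Phi(z):=z^{1-k}\,\Xi(z^k)$ and $\xi:=(\Phi(z),0)$. Then
\[
\left|\iint D_\xi(x,y)\diff\mu\diff\mu-\iint D_\Xi(z^k,\zeta^k)\diff\mu\diff\mu\right|\leq CG(\ell).
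\]
Moreover $|\dv\xi|+|\xi|/|x|\leq C\phi_\ell$ and $\xi\cdot\nabla\re z^k=k\re\Xi(z^k)$.
\end{lemma}

\begin{proof}
We have $|\Phi|=|z|\phi_\ell$ and $|\nabla\Phi|\leq C\phi_\ell$, and the last assertions are immediate. Note that $D_\Phi(z,\zeta)=\re\frac{\Phi(z)-\Phi(\zeta)}{z-\zeta}$. Since $\Phi(\epsilon\zeta)=\epsilon\Phi(\zeta)$ whenever $\epsilon^k=1$, partial fractions give
\[
\frac1k\sum_{\epsilon^k=1}\frac{\Phi(z)-\Phi(\epsilon\zeta)}{z-\epsilon\zeta}=\frac{\Xi(z^k)-\Xi(\zeta^k)}{z^k-\zeta^k}.
\]
By the symmetry of $\mu$, the kernels $D_\Phi(z,\zeta)$ and $D_\Xi(z^k,\zeta^k)$ therefore have the same integral. Also $D_\xi=D_\Phi\cdot(1-|x'-y'|^2/|x-y|^2)$. So the difference to be estimated is at most $2\iint|D_\Phi(z,\zeta)|\,\vartheta(x,y)\diff\mu\diff\mu$. The bounds on $\Phi$ and $\nabla\Phi$ imply
\[
|D_\Phi(z,\zeta)|\leq C\phi_\ell(z)+2\,\frac{|\zeta|}{|z|}\,\phi_\ell(\zeta)\,1_{\{|z|>2|\zeta|\}} .
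\]
By the first inequality in \eqref{thin}, the first term contributes at most $CG(\ell)$. For the second term, fix $y$ and split $\{|z|>2|\zeta|\}$ into the regions $2^j|\zeta|\leq|z|<2^{j+1}|\zeta|$, $j\geq1$. There $d\geq|z|/2$. By \eqref{theta} and the second inequality in \eqref{thin}, the integral of $\vartheta(\cdot,y)$ over each region is bounded by a constant. So the second term contributes at most $C\sum_j2^{-j}G(\ell)$.
\end{proof}

\begin{lemma}
\label{lem three}
For $0<\ell<\ell'$ we have
\begin{align}
\ell G(\ell)^2&\leq2k\lambda N+CG(\ell),\label{upper}\\
\ell G(\ell)^2&\leq\ell'G(\ell')^2+CG(\ell)+2k\lambda\ell'G(\ell'),\label{monotone}\\
R^{-k}N^2&\leq\ell G(\ell)^2+CG(\ell)+2(1+k\lambda\ell)R^{-k}N.\label{lower}
\end{align}
\end{lemma}

\begin{proof}
We combine \eqref{poh bounded} with Lemma \ref{lem reduction}. The function $\Xi=Z/(|Z|+\ell)$ gives the admissible field $\eta_\ell:=(z\phi_\ell(z),0)$. By \eqref{monotone field} in dimension two,
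\[
\iint D_\Xi(z^k,\zeta^k)\diff\mu\diff\mu=\ell G(\ell)^2+\iint J(z^k,\zeta^k)\phi_\ell(z)\phi_\ell(\zeta)\diff\mu\diff\mu .
\]
The last term is nonnegative and nonincreasing in $\ell$. Since $|\Xi|\leq1$, the field $\eta_\ell$ yields \eqref{upper}. The field $\eta_\ell-\eta_{\ell'}$ is admissible as well. It yields \eqref{monotone}, because $|z|^k(\phi_\ell-\phi_{\ell'})\leq\ell'\phi_{\ell'}$.

For \eqref{lower}, let $\xi$ correspond to $\Xi=|Z|/(|Z|+\ell)$. The field $R^{-k}x-\xi$ is admissible, since $|\xi|\leq R^{1-k}$ for $|z|=R$. It remains to note that $|D_\Xi(z^k,\zeta^k)|\leq\ell\phi_\ell(z)\phi_\ell(\zeta)$, and that $R^{-k}\re Z-\Xi(Z)\leq\ell R^{-k}$ for $|Z|\leq R^k$.
\end{proof}

Inequality \eqref{upper} implies $\ell G(\ell)\leq C+(2k\lambda N\ell)^{1/2}$. With $\ell=r^k$ and \eqref{total mass} we obtain, for all $r>0$,
\begin{equation}
\label{growth}
\mu(B_r)\leq\mu(\{|z|<r\})\leq C+C(\lambda N)^{1/2}r^{k/2}\leq C(1+r^{k/2}).
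\end{equation}

\subsection{Compactness}

\begin{proposition}
\label{prop compact}
The symmetric solutions of \eqref{problem}, with $R\geq1$ and parameters in \eqref{path}, form a precompact subset of $C_{\rm loc}(\R^4)$.
\end{proposition}

\begin{proof}
\textit{Step 1. Two local estimates.} For $T\geq1$ and $|x|\leq T/2$, we claim that
\begin{equation}
\label{tail}
\left|\int_{|y|>T}\frac{x-y}{|x-y|^2}\diff\mu(y)\right|\leq C(1+|x|)\,T^{-1/2}.
\end{equation}
For $k=1$ this follows directly from \eqref{growth}. For $k=3$ the integral of $y/|y|^2$ vanishes by symmetry. After adding this term the integrand is $O(|x|/|y|^2)$, and \eqref{growth} applies again. The potential in \eqref{problem} of the mass outside $B_T$ vanishes at the origin. By \eqref{tail} it is therefore bounded in $C^1(B_{T/2})$.

Next we use the argument of Brezis and Merle \cite{BrMe}. Suppose that $\mu(B_{2\delta}(a))\leq\alpha$. By \eqref{growth} and \eqref{tail},
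\[
u(x)\leq C(a,\delta)+\int_{B_{2\delta}(a)}\ln\frac{3\delta}{|x-y|}\diff\mu(y)\qquad\text{for }x\in B_\delta(a).
\]
Jensen's inequality then bounds $e^{4u}$ in $L^p(B_\delta(a))$ whenever $p\alpha<1$. Thus
\begin{equation}
\label{BM}
|x|^{4\beta}e^{4u}\text{ is bounded in }L^p\text{ near }a\text{, for some }p>1,
\end{equation}
provided that $a\neq0$ and $\alpha<1$, or that $a=0$ and $\alpha\leq\frac18$.

\textit{Step 2. No concentration at the origin.} We claim that $\mu(B_{\eps_0})\leq\frac18$ for some fixed $\eps_0>0$. Otherwise there are solutions $u_j$ and radii $\eps_j\to0$ with $\mu_j(B_{\eps_j})=\frac18$. The functions $u_j(\eps_j\,\cdot)$ solve \eqref{problem} with $R_j,\lambda_j,\kappa_j$ replaced by $R_j/\eps_j$, $\lambda_j\eps_j^k$ and $\kappa_j\eps_j^{4+4\beta}$. Their measures $\tilde\mu_j=\mu_j(\eps_j\,\cdot)$ satisfy $\tilde\mu_j(B_r)\leq C(1+(\eps_jr)^{k/2})$, so Step 1 applies to them. A subsequence converges vaguely to a finite, nonzero, symmetric measure. Since $\eps_j^{4+4\beta}\to0$, it follows from \eqref{BM} that this limit is a finite sum $\sum_i\alpha_i\delta_{a_i}$ with $a_i\neq0$ and $\alpha_i\geq1$.

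Let $a_1$ be an atom of maximal norm. We use the equality case of \eqref{poh bounded} for $\tilde\mu_j$. We choose a field which equals $a_1$ near $a_1$ and has compact support away from the origin and the other atoms. Using \eqref{tail} to pass to the limit, we get
\[
\sum_{i\neq1}\alpha_i\,\frac{a_1\cdot(a_1-a_i)}{|a_1-a_i|^2}=\beta .
\]
Every term on the left is positive. For $k=1$ this contradicts $\beta<0$. For $k=3$ the sum is not empty, by symmetry, and this contradicts $\beta=0$. The claim follows.

By \eqref{BM}, the integrals $\int_{B_1}|\ln|y||\diff\mu$ are now uniformly bounded. Hence
\begin{equation}
\label{u lower}
u(x)\geq-C(T)+\int_{B_T}\ln\frac{2T}{|x-y|}\diff\mu(y)\qquad\text{for }T\geq1,\ |x|\leq T/2 .
\end{equation}

\textit{Step 3. No concentration elsewhere.} Take a sequence of solutions with $\mu_j\to\mu_\infty$ vaguely and $R_j\to R_\infty\in[1,\infty]$. Suppose that $\mu_\infty(\{a\})\geq1$ for some $a\neq0$. By symmetry, $\mu_\infty$ has mass at least $k>2(1+\beta)$. In view of \eqref{total mass}, we have $\lambda_j>0$, and so $\kappa_j=1$, for large $j$. By \eqref{u lower}, $\liminf_j e^{4u_j(x)}\geq c|x-a|^{-4}$ near $a$. As $a$ lies in the closure of the convex open set $\Omega_{R_\infty}$, this function is not integrable over $\Omega_{R_\infty}$ near $a$. Fatou's lemma now contradicts \eqref{growth}.

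So \eqref{BM} applies near every point, and the densities of the $\mu_j$ are locally bounded in $L^p$ for some $p>1$. By \eqref{problem} and \eqref{tail}, the $u_j$ are locally bounded and equicontinuous.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{thm existence} for $k=1,3$]
\textit{Step 1. Existence on $\Omega_R$.} Fix $R$. The right side of \eqref{problem} defines a compact map on the symmetric functions in $C(\overline{\Omega_R})$. It depends continuously on $(\lambda,\kappa)$ and is zero for $\lambda=\kappa=0$. By Proposition \ref{prop compact}, its fixed points are bounded along the path \eqref{path}. By the Leray--Schauder theorem there is a solution $u_R$ with $\kappa=1$ and $\lambda=R^{-k/2}$. We denote its measure by $\mu_R$.

\textit{Step 2. A lower bound for the total mass.} By Proposition \ref{prop compact} for $r\leq1$, and by \eqref{growth} for $r\geq1$,
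\[
\int\ln\frac{3R}{|y|}\diff\mu_R=\int_0^{3R}\mu_R(B_r)\,\frac{\diff r}r\leq C\ln(3R)+C(\lambda N)^{1/2}R^{k/2}.
\]
On the set $\Omega_R\cap\{\re z^k>R^k/2\}$, which has measure $cR^4$, we therefore have
\[
u_R\geq\left(\tfrac12-C(\lambda N)^{1/2}\right)R^{k/2}-C\ln(3R).
\]
Since $N\leq8R^{k/2}$ by \eqref{total mass}, the factor in parentheses must be less than $\frac14$ for large $R$. Hence there is $c_0>0$ such that
\begin{equation}
\label{N lower}
R^{-k}N^2=(\lambda N)^2\geq c_0\qquad\text{for all large }R .
\end{equation}

\textit{Step 3. The limit and its volume growth.} By Proposition \ref{prop compact}, along a sequence $R\to\infty$ the $u_R$ converge locally uniformly to a continuous function $u$. It solves $\Delta^2u=|x|^{4\beta}e^{4u}$ on $\R^4$ in the sense of distributions. By elliptic regularity, $u+\beta\ln|x|$ is a smooth solution of the constant $Q$-curvature equation on $\R^4\setminus\{0\}$, and on $\R^4$ if $k=3$.

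By \eqref{growth} we may also assume that the images of the $\mu_R$ under $x\mapsto|z|^k$ converge vaguely to a measure $\nu$ on $[0,\infty)$. The same bound shows that the corresponding functions $G$ converge pointwise to
\[
G_\infty(\ell):=\int\frac{\diff\nu(s)}{s+\ell}\leq C(\ell^{-1}+\ell^{-1/2}).
\]
Since $\lambda\to0$ and $R^{-k}N\to0$, inequalities \eqref{monotone}, \eqref{lower} and \eqref{N lower} give, for $\ell<\ell'$,
\[
c_0-CG_\infty(\ell)\leq\ell G_\infty(\ell)^2\leq\ell'G_\infty(\ell')^2+CG_\infty(\ell).
\]
Let first $\ell'\to\infty$ and then $\ell\to\infty$. We see that $\ell^{1/2}G_\infty(\ell)$ has a finite limit $L>0$. By the Tauberian theorem for the Stieltjes transform \cite[Theorem 1.7.4]{BGT}, this is equivalent to
\[
\nu([0,s])\sim\frac{2L}\pi\,s^{1/2}\qquad\text{as }s\to\infty .
\]

It remains to compare balls with cylinders. Let $0<\eps<1$. If $|z|<(1-\eps)r$ and $|x|\geq r$, then $|x'|\geq\eps r$. By \eqref{thin}, the $\mu_R$-measure of the set of such points is at most $10/\eps^2$. In the limit,
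\[
\nu\big([0,(1-\eps)^kr^k)\big)-\frac{10}{\eps^2}\leq\frac1\gamma\int_{B_r}|x|^{4\beta}e^{4u}\diff x\leq\nu([0,r^k]).
\]
Letting $r\to\infty$ and then $\eps\to0$, we conclude that the volume of $B_r$ for the solution $u+\beta\ln|x|$ is asymptotic to $\frac{2\gamma L}\pi\,r^{k/2}$.
\end{proof}

\end{document}
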